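\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[Ground state transition for the Aubry--Andr\'e model]{A sharp first-order localization transition for the ground state of the Aubry--Andr\'e model in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
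We study the self-dual Aubry--Andr\'e operator on $\ZZ^d$ with a typical symmetric frequency matrix. The hopping is either nearest-neighbor, with $d$ large, or of large finite range, with $d\ge5$. First we show that, near the edge of the spectrum, states concentrated in position decouple at every scale from states concentrated in momentum, uniformly in the coupling $\lambda$. We then deduce that the ground state has a single transition, exactly at the self-dual point: it is an analytic quasi-periodic function for every $\lambda<1$ and it is exponentially localized for every $\lambda>1$. The transition is of first order. At $\lambda=1$ the ground state energy has a corner and, in contrast with dimension one, there is a square summable eigenfunction.
\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the quasi-periodic operator on $\ell^2(\ZZ^d)$ given by
\begin{equation}\label{op}
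(H_{\lambda,\theta}\varphi)(x)=\frac1{2N}\sum_{e\in\cS}\varphi(x+e)+\lambda F(\theta+Ax)\varphi(x),
\qquad F(\theta)=\frac1{2N}\sum_{e\in\cS}\cos(2\pi e\cdot\theta),
\end{equation}
where $\lambda>0$, $\theta\in\TT^d=(\RR/\ZZ)^d$ and $A$ is a $d\times d$ matrix with entries in $\TT$. The set $\cS$ consists of the multiples $\pm1,\dots,\pm L$ of the $d$ coordinate vectors, and $N=dL$. For $L=1$, the operator $-H_{\lambda,\theta}$ is a multiple of the $d$-dimensional Aubry--Andr\'e Hamiltonian. For $L>1$ it is a spread-out version of it. We denote by $E(\lambda)$ the top of the spectrum of $H_{\lambda,\theta}$, and we call a positive solution of $H_{\lambda,\theta}\varphi=E(\lambda)\varphi$ a \emph{ground state}.

We write $|\cdot|$ for the maximum norm on $\RR^d$ and for the corresponding distance to zero on $\TT^d$. Set $\delta=10^{-3}$ and
\begin{equation}\label{scales}
\eta_0=N^{-1/100},\qquad \eta_{j+1}=\eta_j^{1+\delta},\qquad \ell_j=L\,\eta_j^{-\frac12+\delta^2}.
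\end{equation}
The frequency matrix will be subject to two conditions.
\begin{itemize}
\item[(H.1)] $\displaystyle (2N)^{-2}\sum_{e,e'\in\cS}F(A(e-e'))^2\le N^{-1/2}$.
\item[(H.2)] For all $j\ge0$ and all $z\in\ZZ^d$ with $0<|z|\le\ell_j$,
\[
1-F(Az)\ge4\eta_j\quad\text{and}\quad 1-F(A^Tz)\ge4\eta_j .
\]
\end{itemize}
The first is a weak equidistribution condition. The second is Diophantine, and it implies that $E(\lambda)$ does not depend on $\theta$. Among all matrices, and also among symmetric ones, both conditions hold outside a set whose measure tends to zero as $N\to\infty$. For fixed $d$, almost every matrix satisfies them for all large $L$ (see Proposition \ref{prop:typical}).

\medskip
When $A$ is symmetric, Aubry duality exchanges $\lambda$ with $1/\lambda$ and localized states with extended ones. For $d=L=1$ this led Aubry and Andr\'e \cite{AA} to predict a transition at $\lambda=1$, which was proved by Jitomirskaya \cite{J99}; see \cite{AYZ} for its arithmetic refinement. At the self-dual point the one-dimensional operator has no summable eigenfunctions \cite{De}, and in fact no eigenvalues at all \cite{J21}.

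For $d\ge2$ the operator \eqref{op} is in general not a sum of one-dimensional operators, and the rigorous results known to us are perturbative. Localization at large coupling was proved for various classes of potentials by Bourgain, Goldstein and Schlag \cite{BGS}, Bourgain \cite{Bo}, Jitomirskaya, Liu and Shi \cite{JLS}, and recently by Cao, Shi and Zhang \cite{CSZ}. Extended states at small coupling or high energy were constructed in \cite{Kr,KPS}. The existence problem for quasi-periodic ground states goes back to Kozlov \cite{Ko}, who treated small potentials. None of these results reaches the transition.

Duality by itself does not locate the transition, because it leaves room for an intermediate phase around $\lambda=1$. For the model \eqref{op} with $d=3$ and $L=1$, such a phase is indeed seen numerically in the bulk of the spectrum, by Devakul and Huse \cite{DH} and by Das, Vidmar and Hopjan \cite{DVH}. On the other hand, the computations of Szab\'o and Schneider \cite{SS} in dimension two indicate that the ground state localizes exactly at the self-dual point. To our knowledge, such a statement has not been proved for any non-separable Aubry--Andr\'e model. We prove it here for $d\ge5$ and $dL$ large.

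\medskip
Section \ref{sec:prel} contains preliminary material. In Section \ref{sec:cutoff} we regularize the resolvent at energy $E(\lambda)$ with two cutoffs, one near the maxima of the potential and one near zero momentum. In Section \ref{sec:ind} we lower both cutoffs together and show that the two regions decouple (Theorem \ref{thm:ind}). The small parameter is $1/N$, and there is no restriction on $\lambda$. Finally, in Section \ref{sec:gs} we remove the cutoffs and obtain the main result, Theorem \ref{thm:main}. For $d\ge5$, $dL$ larger than an absolute constant and $A$ symmetric satisfying (H.1) and (H.2), it gives the following picture.
\begin{itemize}
\item[(i)] For every $\lambda>1$, the operator $H_{\lambda,0}$ has an exponentially decaying ground state.
\item[(ii)] For every $\lambda<1$ and every $\theta$, there is a ground state $\Psi(\theta+Ax)$ with $\Psi$ real analytic and positive on $\TT^d$, and $E(\lambda)$ is not an eigenvalue.
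\item[(iii)] For $\lambda=1$, the operator $H_{1,0}$ has a ground state in $\ell^2\setminus\ell^1$, and the derivative of $E$ has a jump of size close to one.
\end{itemize}
For a non-symmetric matrix the same holds with $1$ replaced by a number $\lambda_c(A)$ such that $\lambda_c(A)\lambda_c(A^T)=1$.

\section{Preliminaries}\label{sec:prel}
From now on $d\ge5$ and $N\ge N_0$, where $N_0$ is a sufficiently large absolute constant. The letters $C,c$ denote positive absolute constants, and any dependence on a parameter is shown by a subscript. We write $O(t)$ for a number or an operator of norm at most $Ct$. Inequalities of the form $C\eta_j^c\le1$ will be used without comment, as well as
\begin{equation}\label{poly}
d,L\le N\le\eta_j^{-100},\qquad \ell_j\le\eta_j^{-101}.
\end{equation}

\subsection{Aubry duality}
For a bounded function $h$ on $\TT^d$, let $h(P)$ be the Fourier multiplier on $\ell^2(\ZZ^d)$ with symbol $h$, and let $h(\Theta)$ be the multiplication by $h(\theta+Ax)$. Then $H_{\lambda,\theta}=K+\lambda V$, with $K=F(P)$ and $V=F(\Theta)$. We identify a family $X=(X_\theta)$ with an operator on $\cH=L^2(\TT^d;\ell^2(\ZZ^d))$, whose norm is the essential supremum of $\|X_\theta\|$. Following \cite{GJLS}, consider the unitary map of $\cH$
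\[
(\mathcal Uf)(k,n)=\sum_{x\in\ZZ^d}\int_{\TT^d}e^{-2\pi i[k\cdot x+n\cdot(\theta+Ax)]}f(\theta,x)\,d\theta .
\]
If $h$ is even, $\mathcal U$ carries $h(P)$ and $h(\Theta)$ to the operators $h(\Theta)$ and $h(P)$ associated with $A^T$, as one checks on characters. In particular it carries $K+\lambda V$ to $\lambda K+V$.

\subsection{The frequency matrix}
Since $2(1-F(\theta))$ is the average of $|1-e^{2\pi ie\cdot\theta}|^2$ over $\cS$, the function $\sqrt{1-F}$ is subadditive, and
\begin{equation}\label{Fdiff}
\begin{gathered}
|F(\phi+\theta)-F(\phi)|^2\le2(1-F(\theta)),\\
|F(\phi+\theta)+F(\phi-\theta)-2F(\phi)|\le2(1-F(\theta)).
\end{gathered}
\end{equation}
We also have $\int F^2=1/(2N)$ and
\begin{equation}\label{Flow}
1-F(\theta)\ge\frac1{2d}\sum_{i=1}^d\min(1,L^2|\theta_i|^2).
\end{equation}
For \eqref{Flow}, use $1-\cos2\pi s\ge8s^2$ on $[-\frac12,\frac12]$ if $|\theta_i|\le\frac1{2L}$, and $\sum_{l=1}^L\cos2\pi l\theta_i\le1/(4|\theta_i|)$ otherwise. The open sets
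\[
W_j=\{\theta\in\TT^d:1-F(\theta)<\eta_j\}
\]
therefore shrink to $\{0\}$.

\begin{lemma}\label{lem:A}
Suppose that $A$ satisfies {\rm(H.1)} and {\rm(H.2)}. Then so does $A^T$, the spectrum of $H_{\lambda,\theta}$ does not depend on $\theta$, and $\|KV\|\le N^{-1/8}$. Moreover, for all $\theta$ and $j$, distinct points of $\{x:\theta+Ax\in W_j\}$ are at distance greater than $\ell_j$.
\end{lemma}
\begin{proof}
Let $B$ be the matrix with entries $(2N)^{-1}e^{2\pi in\cdot Ae}$, where $e,n\in\cS$. The left-hand side of (H.1) equals $\operatorname{tr}(BB^*)^2=\operatorname{tr}(B^*B)^2$. Hence (H.1) is invariant under transposition, and it gives $\|B\|\le N^{-1/8}$. Applying $B$ to the vector $(e^{2\pi in\cdot\phi})_{n}$ we get $(2N)^{-1}\sum_eF(\phi+Ae)^2\le\|B\|^2$ for all $\phi$. By the Cauchy--Schwarz inequality, $|KVf|^2\le\|B\|^2K(|f|^2)$ pointwise, and so $\|KV\|\le\|B\|$.

By (H.2), $A^Tn\ne0$ in $\TT^d$ for $n\neq0$. Thus $A\ZZ^d$ is dense in $\TT^d$, and the claim on the spectrum follows from translation covariance and norm continuity in $\theta$. Finally, if $\theta+Ax$ and $\theta+Ay$ belong to $W_j$, then $1-F(A(x-y))<4\eta_j$, and (H.2) applies.
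\end{proof}

\begin{proposition}\label{prop:typical}
Let $A$ be uniformly distributed among all matrices, or among symmetric matrices, with entries in $\TT$. Then {\rm(H.1)} and {\rm(H.2)} hold with probability at least $1-N^{-c}$. For fixed $d$, almost surely they hold for all sufficiently large $L$.
\end{proposition}
\begin{proof}
In both cases $Az$ and $A^Tz$ are uniform on $\TT^d$ for $z\ne0$, being images of $A$ under surjective homomorphisms. The left-hand side of (H.1) thus has mean at most $1/N$, and (H.1) fails with probability at most $N^{-1/2}$. By \eqref{Flow} and \eqref{poly}, the measure of $\{1-F<4\eta_j\}$ is at most
\[
e^{4d}\int e^{-d(1-F)/\eta_j}\le e^{4d}\Big(\frac{\sqrt{2\pi\eta_j}}L+e^{-1/(2\eta_j)}\Big)^d\le\Big(\frac{C\sqrt{\eta_j}}L\Big)^d .
\]
Summing over at most $(3\ell_j)^d$ points, we see that (H.2) fails with probability at most $2\sum_j(C\eta_j^{\delta^2})^d\le\eta_0^{\delta^2}$.

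Now fix $d$ and put $\sigma=\delta^2/202$. By the Borel--Cantelli lemma, almost surely $|Az|$ and $|A^Tz|$ are at least $c_A|z|^{-1-\sigma}$ for all $z\ne0$. By \eqref{Flow} and \eqref{poly}, the left-hand sides in (H.2) are then at least $c_{A,d}\,\eta_j^{1-\delta^2}$, which exceeds $4\eta_j$ for large $L$. Next, $F^2\le\Phi_L$, where $\Phi_L(\theta)=d^{-1}\sum_i\min(1,(L|\theta_i|)^{-2})$ decreases in $L$ and has integral at most $4/L$. Hence the maximum of the left-hand side of (H.1) over $2^p\le L<2^{p+1}$ has mean at most $C2^{-p}$. The Markov inequality and the Borel--Cantelli lemma complete the proof.
\end{proof}

In the rest of the paper $A$ satisfies (H.1) and (H.2).

\subsection{Two estimates on $\ell^2(\ZZ^d)$}
For an operator $X$ and $k\in\RR^d$, set $X[k]=e^{-2\pi ik\cdot x}Xe^{2\pi ik\cdot x}$, so that $h(P)[k]=h(P+k)$. The symbol $\partial_v$ always denotes a derivative in a direction $v$ with $|v|\le1/L$. The first estimate is a form of Jackson's approximation theorem.

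\begin{lemma}\label{lem:trunc}
Suppose that $X[k]$ is smooth in $k$ and $\|\partial_v^nX[k]\|\le b$ for all $v$ and $k$. For every $r>0$ there is an operator $X^\flat$ with the same diagonal as $X$, such that $X^\flat(x,y)=0$ for $|x-y|\ge r$ and
\[
\|X^\flat\|\le2^n\|X\|,\qquad\|X-X^\flat\|\le C_n\,d\,(L/r)^n\,b .
\]
\end{lemma}
\begin{proof}
Let $\xi_1,\dots,\xi_d$ be independent, with a fixed Schwartz density whose Fourier transform is supported in $(-1,1)$. Define
\[
X^\flat=\sum_{i=1}^n(-1)^{i+1}\binom ni\,\EE X[i\xi/r].
\]
The first three properties are clear. The operator $X-X^\flat$ is the mean of an $n$th difference with step $\xi/r$. Its norm is at most $b(L/r)^n\EE|\xi|^n$, and $\EE|\xi|^n\le C_nd$.
\end{proof}

The second estimate is an uncertainty principle for sparse sets.

\begin{lemma}\label{lem:sieve}
Let $1\le r\le\ell_j$, and let $U$ be the $r$-neighborhood in $\ZZ^d$ of a set whose points are at mutual distances greater than $\ell_j$. Then $\|\mathbf 1_{W_j}(P)\mathbf 1_U\|\le(Cr/\ell_j)^{d/2}$.
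\end{lemma}
\begin{proof}
Write $\ell=\ell_j$ and let $q$ be the probability on $\ZZ^d$ proportional to $\exp(-\sum_i|x_i|/\ell)$. Its Fourier transform is
\[
\hat q(k)=\prod_{i=1}^d\Big(1+\frac{\sin^2\pi k_i}{\sinh^2(1/2\ell)}\Big)^{-1}\ge\prod_{i=1}^d(1+4\ell^2\sin^2\pi k_i)^{-1}.
\]
By \eqref{poly}, $\log(1+4\ell^2)\le(\ell/L)^2$. Together with \eqref{Flow} this gives $-\log\hat q\le Cd(\ell/L)^2(1-F)$, which is at most $Cd$ on $W_j$. Therefore, by the Cauchy--Schwarz inequality,
\[
\|\mathbf 1_{W_j}(P)\mathbf 1_U\|^2\le C^d\|\hat q(P)\mathbf 1_U\|^2\le C^d\sup_xq(U-x).
\]
The $q$-measure of a cube of radius $r$ is at most $(Cr/\ell)^d$ times that of the concentric cube of radius $\ell/2$, because $q$ varies by a factor at most $e^{2d}$ on their union. The cubes of radius $\ell/2$ around the given points are disjoint, so $q(U-x)\le(Cr/\ell)^d$.
\end{proof}

\section{Resolvents with two cutoffs}\label{sec:cutoff}
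Fix $\lambda>0$. Dividing by $\max(1,\lambda)$, we work with
\[
H=\hat\kappa K+\kappa V,\qquad \max(\kappa,\hat\kappa)=1,\qquad E=E(\lambda)/\max(1,\lambda).
\]
Duality exchanges $(A,\kappa,\hat\kappa)$ with $(A^T,\hat\kappa,\kappa)$ and preserves $E$. A hat on a function will indicate that it is constructed from the dual data. Testing with $\delta_0$ at $\theta=0$ gives $E\ge\kappa$, and by duality $E\geq\hat\kappa$. Thus $1\le E\le2$.

Let $\chi$ be a fixed smooth nonincreasing function, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Define
\[
w_j=\eta_j\,\chi\Big(\frac{1-F}{\eta_j}\Big),\qquad M_j=E-H+w_j(P)+w_j(\Theta).
\]
Note that $w_{j+1}\le w_j$ and that $w_j$ vanishes outside $W_j$. If $M_j\ge\eta_j/100$, we put
\[
G_j=M_j^{-1},\qquad g_j(\theta)=G_{j,\theta}(0,0),\qquad m_j=\frac1{g_j}-w_j .
\]
The function $g_j$ is smooth and even, it satisfies $\frac16\le g_j\le100/\eta_j$, and the diagonal of $G_j$ is $g_j(\Theta)$. Since $1/g_j(\theta)$ is the minimum of $\langle f,M_{j,\theta}f\rangle$ under the constraint $f(0)=1$, and since $H\le E$,
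\begin{equation}\label{mpos}
m_j\ge0 .
\end{equation}
Set $\Pi_j=\mathbf 1_{W_j}(\Theta)$, $\hat\Pi_j=\mathbf 1_{W_j}(P)$, and let $\cR_j$ be the external direct sum $\Ran\Pi_j\oplus\Ran\hat\Pi_j$. Define $J_j:\cR_j\to\cH$ by $J_j(f_1,f_2)=f_1+f_2$, and
\[
D_j=\diag\big(g_j(\Theta)^{-1},\hat g_j(P)^{-1}\big),\qquad Z_j=G_jJ_jD_j,\qquad R_j=D_jJ_j^*G_jJ_jD_j-D_j .
\]
Thus $R_j$ measures how far the resolvent on $\cR_j$ is from being diagonal. The map $\mathcal U$ carries these operators to those of the dual data, with the two components of $\cR_j$ exchanged.

Put
\[
a=\min\Big(\frac d{25},6\Big)\ge\frac15,\qquad\rho_j=\frac{\eta_j}{\eta_{j+1}}=\eta_j^{-\delta},\qquad\ep_j=\eta_0^{1/10}+\sum_{i<j}\eta_i^{1/10},
\]
and note that $\ep_j\le\ep:=3N^{-1/1000}$. We say that $(\mathrm P_j)$ holds if the following conditions are met.
\begin{itemize}
\item[(a)] $M_j\ge\eta_j/100$.
\item[(b)] $\|R_j\|\le\eta_j^{1+a}$.
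\item[(c)] $\|Z_j-J_j\|\le\ep_j$.
\item[(d)] Either $m_j\ge\eta_j$ on $W_j$, or else $\kappa\ge\frac12$ and
\begin{equation}\label{curv}
|m_j-m_j(0)-\kappa(1-F)|\le\ep_j(1-F)\quad\text{on }W_j .
\end{equation}
The pair $(\hat m_j,\hat\kappa)$ also satisfies one of these two alternatives.
\end{itemize}
This property is invariant under duality. By \eqref{mpos}, condition (d) implies $m_j\ge(1-F)/4$ on $W_j$. Consequently
\begin{equation}\label{gap}
m_j+w_{j+1}\ge\eta_{j+1}/8\quad\text{and}\quad\hat m_j+w_{j+1}\ge\eta_{j+1}/8\quad\text{on }W_j .
\end{equation}
In the proofs we write $\eta=\eta_j$ and $\rho=\rho_j$.

\begin{lemma}\label{lem:der}
If {\rm(a)} holds, then for all $n\ge1$
\begin{gather*}
|\partial_v^nw_j|\le C_n\eta_j^{1-\frac n2},\qquad\|\partial_v^nG_{j,\theta}[k]\|\le C_n\eta_j^{-1-\frac n2},\qquad
|\partial_v^n(1/g_j)|\le C_n\eta_j^{-\frac n2}/g_j,
\end{gather*}
where the derivative of $G_{j,\theta}[k]$ is taken in $k$. The last bound also holds for $\hat g_j$.
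\end{lemma}
\begin{proof}
We have $|\partial_v^nF|\le(2\pi)^n$ and $|\partial_vF|\le C\sqrt{1-F}$. Hence $|\partial_v^nF|\le C_n\eta^{1-n/2}$ on $W_j$ for all $n\ge1$, and the chain rule gives the first bound.

Let $M(t)$ stand for either $M_{j,\theta}[k+tv]$ or $M_{j,\theta+tv}$, and let $G(t)$ be its inverse. Then $M(t)\ge\eta/100$ and $\|M^{(n)}\|\le C_n\eta^{1-n/2}$ for $n\ge2$. From
\[
0\le M(t\pm\sqrt\eta)\le M(t)\pm\sqrt\eta\,M'(t)+C\eta
\]
we obtain $\pm M'\le C\eta^{-1/2}M$. Thus $\|G^{1/2}M^{(n)}G^{1/2}\|\le C_n\eta^{-n/2}$ for all $n\ge1$. Differentiating $G'=-GM'G$ repeatedly, we find $G^{(n)}=G^{1/2}B_nG^{1/2}$ with $\|B_n\|\le C_n\eta^{-n/2}$. The first choice of $M(t)$ gives the second bound. The other choice gives $|\partial_v^ng_j|\le C_n\eta^{-n/2}g_j$, which implies the third.
\end{proof}

The next two lemmas start the induction.

\begin{lemma}\label{lem:early}
If {\rm(a)} holds and $\eta_j\ge N^{-1/4}$, then {\rm(d)} holds.
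\end{lemma}
\begin{proof}
Let $S_\theta$ be the inverse of the compression of $M_{j,\theta}$ to $\ell^2(\ZZ^d\setminus\{0\})$, and let $b$ be the restriction of $(\hat\kappa K-w_j(P))\delta_0$ to $\ZZ^d\setminus\{0\}$. Then $\|S_\theta\|\le100/\eta$ and $\|b\|^2\le\int(2F)^2=2/N$. The Schur complement formula reads
\[
m_j(\theta)=E-\kappa F(\theta)+\int w_j-\langle b,S_\theta b\rangle .
\]
If $\kappa<\frac12$, this gives $m_j\ge\frac12-C/(N\eta)\ge\eta$.

Suppose that $\kappa\ge\frac12$. We have $\kappa F-w_j=f(F)$ with $|f'|\le C$ and $|f''|\le C/\eta$. By \eqref{Fdiff}, the operators $\Delta_\theta=M_{j,\theta}-M_{j,0}$ satisfy
\[
\|\Delta_\theta\|^2\le C(1-F(\theta)),\qquad\|\Delta_\theta+\Delta_{-\theta}\|\le C\eta^{-1}(1-F(\theta)).
\]
The identity $S_\theta=S_0-S_0\Delta_\theta S_0+S_0\Delta_\theta S_\theta\Delta_\theta S_0$ then yields $\|S_\theta+S_{-\theta}-2S_0\|\le C\eta^{-3}(1-F(\theta))$. As $m_j$ is even, \eqref{curv} holds with the constant $CN^{-1}\eta^{-3}\le CN^{-1/4}\le\ep_j$. The claim for $\hat m_j$ follows by duality.
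\end{proof}

\begin{lemma}\label{lem:first}
Property $(\mathrm P_0)$ holds, and $E\le1+2\eta_0$.
\end{lemma}
\begin{proof}
Let $X=(\hat\kappa F-w_0)(P)$ and $Y=(\kappa F-w_0)(\Theta)$. Both symbols are at most $1-\eta/2$ and are bounded in absolute value by $2|F|$. Since $F\ge\frac12$ on $W_0$, Lemma \ref{lem:A} shows that $XY$, $X\Pi_0$ and $\hat\Pi_0\Pi_0$ are $O(\eta^{12})$. For $s\ge1-\eta/4$ we have
\[
s(s-X-Y)=(s-X)(s-Y)-XY,
\]
and $(s-X)(s-Y)$ has an inverse of norm at most $16\eta^{-2}$. So $s-X-Y$ is invertible for all such $s$, and $X+Y\le1-\eta/4$. This proves (a) and the bound on $E$.

Next, $G_0\Pi_0(E-Y)=\Pi_0+G_0X\Pi_0=\Pi_0+O(\eta^{11})$. Taking diagonals, we get $g_0(E-\kappa F+w_0)=1+O(\eta^{11})$ on $W_0$. Hence $G_0\Pi_0g_0(\Theta)^{-1}=\Pi_0+O(\eta^{11})$, and by duality $Z_0=J_0+O(\eta^{11})$. Since $J_0^*J_0=1+O(\eta^{12})$, we also have $R_0=D_0(J_0^*Z_0-1)=O(\eta^{11})$. This gives (b) and (c), while (d) follows from Lemma \ref{lem:early}.
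\end{proof}

We now describe what happens when the cutoffs are lowered.

\begin{proposition}\label{prop:lower}
Assume $(\mathrm P_j)$. Let $0\le u,\hat u\le w_j$ be continuous functions such that $m_j+u$ and $\hat m_j+\hat u$ are at least $\eta_{j+1}/8$ on $W_j$. Set
\[
M=E-H+\hat u(P)+u(\Theta),\qquad D=\diag\big((m_j+u)(\Theta),(\hat m_j+\hat u)(P)\big)\ \text{ on }\cR_j .
\]
Then $M\ge\eta_{j+1}/100$, and $G=M^{-1}$ satisfies
\begin{align}
DJ_j^*GJ_jD&=D+R_j+O(\rho_j\eta_j^{1+2a}),\label{low1}\\
GJ_jD&=Z_j+O(\rho_j\eta_j^a).\label{low2}
\end{align}
\end{proposition}
\begin{proof}
Write $J=J_j$ and $\Gamma_j=J^*G_jJ=D_j^{-1}(1+R_jD_j^{-1})$. Since $\|D_j^{-1}\|\le100/\eta$, this operator is invertible, and
\[
\Gamma_j^{-1}=D_j-R,\qquad\text{where }R=(1+R_jD_j^{-1})^{-1}R_j=R_j+O(\eta^{1+2a})
\]
is self-adjoint. We have $D_j-R\ge D-R\ge\eta_{j+1}/16$. Hence $\Gamma=(D-R)^{-1}$ satisfies $0\le\Gamma_j\le\Gamma\le16/\eta_{j+1}$. Put
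\[
T=G_jJ\Gamma_j^{-1}=Z_j(1-D_j^{-1}R)=Z_j+O(\eta^a).
\]
By (c) and $\|J\|\le\sqrt2$, we have $\|T\|\le2$. Because $M=M_j-J(\Gamma_j^{-1}-\Gamma^{-1})J^*$ and $J^*G_j=\Gamma_jT^*$,
\[
MT=J\Gamma^{-1},\qquad MG_j=1-J(1-\Gamma^{-1}\Gamma_j)T^* .
\]
It follows that the positive operator
\[
G=G_j+T(\Gamma-\Gamma_j)T^*
\]
is the inverse of $M$. Its norm is at most $100/\eta+64/\eta_{j+1}\le100/\eta_{j+1}$. Moreover $GJ=T\Gamma$ and $J^*GJ=\Gamma$. Now \eqref{low1} and \eqref{low2} follow from $D\Gamma D=D+R+R\Gamma R$ and $\Gamma D=1+\Gamma R$.
\end{proof}

\section{Decoupling at all scales}\label{sec:ind}

\begin{theorem}\label{thm:ind}
For every $\lambda>0$, property $(\mathrm P_j)$ holds for all $j\ge0$. Moreover,
\begin{equation}\label{incr}
\sup_{W_j}|m_{j+1}-m_j|\le C\rho_j\eta_j^{1+2a},\qquad\big\|Z_{j+1}-Z_j|_{\cR_{j+1}}\big\|\le\eta_j^{1/10}.
\end{equation}
\end{theorem}

Let us first indicate where the ingredients come from. Iterated Schur complements near a spectral threshold are used by Bach, Fr\"ohlich and Sigal \cite{BFS}, and the arithmetic separation of resonant sites is classical in quasi-periodic multiscale analysis; see \cite{FSW}. The use of a large dimension or a large range follows Hara and Slade \cite{HS}. A first-order crossing between a localized and an extended state is known in the quantum random energy model \cite{MW}. What is particular here is that both resonant regions are present at every scale and have to be treated together. At energy scale $\eta$ their coupling is roughly $\eta^{d/4}$, which is negligible with respect to $\eta$ when $d>4$.

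\begin{proof}
In view of Lemma \ref{lem:first}, we assume $(\mathrm P_j)$ and prove \eqref{incr} and $(\mathrm P_{j+1})$. This is done in three steps.

\medskip\noindent\textit{Step 1.}
By \eqref{gap}, Proposition \ref{prop:lower} applies with $u=\hat u=w_{j+1}$, and gives (a) at scale $j+1$. The first diagonal block of $R_j$ is
\begin{equation}\label{block}
g_j(\Theta)^{-1}\Pi_j\big(G_j-g_j(\Theta)\big)\Pi_j\,g_j(\Theta)^{-1},
\end{equation}
and its diagonal entries vanish. So, with $\nu=m_j+w_{j+1}\ge\eta/(8\rho)$, formula \eqref{low1} gives $\nu^2g_{j+1}=\nu+O(\rho\eta^{1+2a})$ on $W_j$, first almost everywhere and then by continuity. Hence $1/g_{j+1}=\nu+O(\rho\eta^{1+2a})$, which is the first bound in \eqref{incr}. The same holds for the dual data.

Thus the operator $D'=\diag(g_{j+1}(\Theta)^{-1},\hat g_{j+1}(P)^{-1})$ on $\cR_j$ satisfies
\[
D'=D+O(\rho\eta^{1+2a}),\qquad Q:=D'D^{-1}=1+O(\rho^2\eta^{2a}).
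\]
Multiplying \eqref{low2} by $Q$ on the right, we obtain the second bound in \eqref{incr}, and hence (c). Let $\mathsf P$ be the projection of $\cR_j$ onto $\cR_{j+1}$, which commutes with $D$ and $D'$. Multiplying \eqref{low1} by $Q\mathsf P$ on both sides and using $QDQ-D'=Q(D'-D)$, we get
\begin{equation}\label{newton}
\|R_{j+1}\|\le2\|\mathsf PR_j\mathsf P\|+C\rho\eta^{1+2a}.
\end{equation}

\medskip\noindent\textit{Step 2.}
To estimate $\mathsf PR_j\mathsf P$, we apply Lemma \ref{lem:trunc} in each fiber, with
\[
r=L\eta^{-\frac12-\delta^2},\qquad n=110\,\delta^{-2},\qquad b=C\eta^{-1-\frac n2}.
\]
By \eqref{poly}, the truncation error is at most $Cd\,\eta^{n\delta^2-1}\le C\eta^9$. Note also that
\begin{equation}\label{ratio}
r/\ell_{j+1}=\rho^{-\frac12+2\delta+\delta^2}\le\rho^{-0.497}.
\end{equation}
Lemma \ref{lem:der} allows us to truncate $G_j$. Since $r\le\ell_{j+1}$, Lemma \ref{lem:A} gives $\Pi_{j+1}(G_j^\flat-g_j(\Theta))\Pi_{j+1}=0$. By \eqref{block}, the first diagonal block of $\mathsf PR_j\mathsf P$ is $O(\eta^9)$. By duality, so is the second.

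Since $w_j=\eta$ on $W_{j+1}$, the off-diagonal blocks are $\hat\Pi_{j+1}Y\Pi_{j+1}$ and its adjoint, where
\[
Y=\eta^{-1}w_j(P)\,\hat g_j(P)^{-1}\,G_j\,g_j(\Theta)^{-1}\Pi_j .
\]
This is an off-diagonal block of $R_j$ multiplied by a contraction, so $\|Y\|\le\eta^{1+a}$. Lemma \ref{lem:der} and the Leibniz rule give $\|\partial_v^nY[k]\|\le b$. In the fiber $\theta$, the vectors in the range of $Y^\flat\Pi_{j+1}$ are supported in the $r$-neighborhood of $\{x:\theta+Ax\in W_{j+1}\}$. Lemma \ref{lem:sieve} and \eqref{ratio} therefore give
\[
\|\hat\Pi_{j+1}Y\Pi_{j+1}\|\le2^n(Cr/\ell_{j+1})^{d/2}\eta^{1+a}+C\eta^9\le C\rho^{-0.248\,d}\eta^{1+a}+C\eta^9 .
\]
Because $d\ge5$, we have
\begin{equation}\label{five}
0.248\,d\ge1.04+\frac d{25}\ge1.04+a .
\end{equation}
Substituting into \eqref{newton} and dividing by $\eta_{j+1}^{1+a}=(\eta/\rho)^{1+a}$, we arrive at
\[
\eta_{j+1}^{-1-a}\|R_{j+1}\|\le C\rho^{-0.04}+C\eta+C\rho^{2+a}\eta^a\le1 .
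\]
This proves (b).

\medskip\noindent\textit{Step 3.}
It remains to prove (d), and by duality we only consider $m_{j+1}$. By Lemma \ref{lem:early} we may assume $\eta_{j+1}<N^{-1/4}$, so that $d\le\eta^{-5}$. If $m_j\ge\eta$ on $W_j$, then $m_{j+1}\ge\eta_{j+1}$ on $W_{j+1}$ by \eqref{incr}. Otherwise $\kappa\ge\frac12$, \eqref{curv} holds, and $m_j(0)<\eta$. In this case $1/g_j$ and $1/g_{j+1}$ are at most $5\eta$ on $W_j$. By \eqref{incr} and Lemma \ref{lem:der}, the even function $f=m_{j+1}-m_j$ satisfies
\[
|f|\le C\rho\eta^{1+2a},\qquad|\partial_v^4f|\le C\rho^2\eta^{-1}\qquad\text{on }W_j .
\]
Let $h=\eta^{(1+a)/2}$. Since $1-F(sv)\le2\pi^2s^2$, the points $sv$ with $|s|\le h$ lie in $W_j$. For such $s$,
\[
f(sv)-f(0)=\beta s^2+O(\rho^2\eta^{-1}s^4),
\]
and the choice $s=h$ shows that $|\beta|\le C\rho^2\eta^a$. We use this expansion when $L|\theta|\le h$, and the bound $|f|\le C\rho\eta^ah^2$ when $L|\theta|>h$. Together with \eqref{Flow}, this gives for all $\theta\in W_j$
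\[
|f(\theta)-f(0)|\le C\rho^2\eta^a\min(1,L^2|\theta|^2)\le Cd\rho^2\eta^a(1-F(\theta)).
\]
If $d\ge150$, then $a=6$ and $d\eta^a\le\eta$. If $d<150$, then $d\eta^a\le150\,\eta^{1/5}$. In both cases $Cd\rho^2\eta^a\le\eta^{1/10}=\ep_{j+1}-\ep_j$. Hence \eqref{curv} holds at scale $j+1$, which closes the induction.
\end{proof}

\section{Localized and extended ground states}\label{sec:gs}

\subsection{Removal of the cutoffs}
For $\theta\in W_j$, the vector $G_{j,\theta}\delta_0/g_j(\theta)$ is a column of the first component of $Z_j$, and it is continuous in $\theta$. By Theorem \ref{thm:ind}, the limits
\[
\psi=\lim_{j\to\infty}\frac{G_{j,0}\delta_0}{g_j(0)}\quad\text{in }\ell^2(\ZZ^d),\qquad\mu=\lim_{j\to\infty}m_j(0)\ge0
\]
exist. Since $M_j\to E-H$ in norm, at $\theta=0$ they satisfy
\begin{equation}\label{psi}
(E-H)\psi=\mu\delta_0,\qquad\psi(0)=1,\qquad\|\psi-\delta_0\|\le\ep .
\end{equation}
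Let $\hat\psi$ and $\hat\mu$ be the corresponding limits for the dual data.

\begin{proposition}\label{prop:dich}
At least one of the numbers $\mu$, $\hat\mu$ is zero. If $\hat\mu>0$, then $\psi$ decays exponentially, and for all large $j$ and all $\theta$
\begin{equation}\label{tilde}
E-H+w_j(\Theta)\ge\eta_j/100 .
\end{equation}
\end{proposition}
\begin{proof}
Suppose that $\hat\mu>0$.

\medskip\noindent\textit{Step 1.}
The functions $\hat m_i$ are continuous, their increments obey the summable bounds \eqref{incr}, and the sets $W_j$ shrink to $\{0\}$. Hence $\hat m_j\ge\hat\mu/2\ge\eta_j$ on $W_j$ for large $j$, and we may take $\hat u=0$ in Proposition \ref{prop:lower}. If $\mu$ were positive too, we could take $u=\hat u=0$ and obtain $E-H\ge\eta_{j+1}/100$, contrary to the definition of $E$. So $\mu=0$. The choice $\hat u=0$, $u=w_{j+1}$ proves \eqref{tilde}.

Let $\widetilde G_j$ be the inverse of the operator in \eqref{tilde}, let $s_j=(w_j-w_{j+1})^{1/2}(\Theta)$, and let $X_j$ be the off-diagonal part of $s_j\widetilde G_js_j$. With $\hat u=0$ and $u=w_j$, formula \eqref{low1} gives $\Pi_j\widetilde G_j\Pi_j=\Pi_jg_j(\Theta)+O(\eta_j^{a-1})$. Since $s_j^2\le\eta_j$,
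\begin{equation}\label{X}
\|X_j\|\le C\eta_j^a .
\end{equation}
By continuity this holds in every fiber, and for the rest of the proof $\theta=0$.

\medskip\noindent\textit{Step 2.}
For $\gamma\ge0$, let $\|X\|_\gamma$ be the supremum of $\|e^{b\cdot x}Xe^{-b\cdot x}\|$ over all $b\in\RR^d$ with $\sum_l|b_l|\le\gamma$. This norm is submultiplicative, and $|X(x,y)|\le\|X\|_\gamma e^{-\gamma|x-y|}$.

By \eqref{tilde}, $\widetilde G_j^{-1}=\widetilde G_{j+1}^{-1}+s_j^2\ge(1+\frac1{100\rho_j})s_j^2$. So $s_j\widetilde G_js_j$, and hence its diagonal, is at most $1-\frac1{200\rho_j}$. We expand the identity
\[
\widetilde G_{j+1}=\widetilde G_j+\widetilde G_js_j(1-s_j\widetilde G_js_j)^{-1}s_j\widetilde G_j
\]
in a Neumann series around this diagonal, and obtain the implication
\begin{equation}\label{impl}
\|X_j\|_\gamma\le\frac1{400\rho_j}\quad\Longrightarrow\quad
\|\widetilde G_{j+1}\|_\gamma\le\|\widetilde G_j\|_\gamma+400\rho_j\eta_j\|\widetilde G_j\|_\gamma^2 .
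\end{equation}
Fix a large index $i$, which may depend on all the data, and set
\begin{gather*}
\gamma_i=L^{-1}\sqrt{\eta_i/200},\qquad\Lambda_i=200/\eta_i,\\
\gamma_j=\gamma_i\big(\tfrac14+2^{i-j-1}\big),\qquad\Lambda_j=\Lambda_{j-1}^2\qquad(j>i).
\end{gather*}
We claim that
\begin{equation}\label{decay}
\|\widetilde G_j\|_{\gamma_j}\le\Lambda_j\quad\text{for all }j\ge i .
\end{equation}
For $j=i$ this is the Combes--Thomas argument \cite{CT}: the self-adjoint part of $e^{b\cdot x}Ke^{-b\cdot x}$ differs from $K$ by at most $\cosh(L\gamma_i)-1\le\eta_i/200$, and \eqref{tilde} applies. To pass from $j$ to $j+1$, it suffices to check the hypothesis of \eqref{impl} with $\gamma=\gamma_{j+1}$.

If $j=i$, then $\|X_i\|_{\gamma_i}\le400$ and $\gamma_{i+1}=\gamma_i/2$. The three lines theorem and \eqref{X} give $\|X_i\|_{\gamma_{i+1}}\le C\eta_i^{a/2}$, which is enough. If $j>i$, Lemma \ref{lem:A} and the Schur test give
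\[
\|X_j\|_{\gamma_{j+1}}\le\Lambda_j\sum_{|z|>\ell_j}e^{-(\gamma_j-\gamma_{j+1})|z|}.
\]
Put $t=\log(1/\eta_j)$ and $p=\log2/\log(1+\delta)$. Then $2^j\le t^p$ and $\eta_i\ge\eta_j^{1/(1+\delta)}$, whence
\begin{equation}\label{growth}
\log\Lambda_j\le Ct^{p+1},\qquad\ell_j\le e^{101t},\qquad(\gamma_j-\gamma_{j+1})\ell_j\ge c\,t^{-p}e^{\delta t/3}.
\end{equation}
So $\|X_j\|_{\gamma_{j+1}}\le\exp(-e^{\delta t/4})\le1/(400\rho_j)$ for all $j>i$, provided $i$ is large. This proves \eqref{decay}.

\medskip\noindent\textit{Step 3.}
Since $\mu=0$, we have $\psi=\widetilde G_jw_j(\Theta)\psi$ for all large $j$, and $|\psi|\le1$. Given a distant point $x$, choose $j$ with $\ell_{j-1}<2|x|\le\ell_j$. Any $y$ with $Ay\in W_j$ satisfies $y=0$ or $|y|>\ell_j$, and in both cases $|x-y|\ge|x|$. Hence
\[
|\psi(x)|\le\Lambda_j\sum_{|z|\ge|x|}e^{-\gamma_i|z|/4}.
\]
By \eqref{growth}, $\log\Lambda_j=o(\ell_{j-1})=o(|x|)$, and the exponential decay follows.
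\end{proof}

\subsection{The critical coupling}
We return to the normalization \eqref{op} and state the main theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $N_0$ with the following property. Suppose that $d\ge5$, $N=dL\ge N_0$ and $A$ satisfies {\rm(H.1)} and {\rm(H.2)}. Let $\ep=3N^{-1/1000}$. Then there is $\lambda_c=\lambda_c(A)\in(0,\infty)$ such that:
\begin{itemize}
\item[(i)] If $\lambda>\lambda_c$, then $E(\lambda)$ is a simple eigenvalue of $H_{\lambda,0}$, with a positive and exponentially decaying eigenfunction. It is an eigenvalue of $H_{\lambda,\theta}$ if and only if $\theta\in A\ZZ^d$.
\item[(ii)] If $\lambda<\lambda_c$, there is a real analytic function $\Psi>0$ on $\TT^d$ such that $\Psi(\theta+Ax)$ is a ground state of $H_{\lambda,\theta}$ for every $\theta$. The number $E(\lambda)$ is not an eigenvalue for any $\theta$.
\item[(iii)] If $\lambda=\lambda_c$, then $H_{\lambda,0}$ has a ground state in $\ell^2(\ZZ^d)\setminus\ell^1(\ZZ^d)$. There is also a nonnegative $\Psi\in L^2(\TT^d)$ with mean one such that $\varphi(x)=\Psi(\theta+Ax)$ solves $H_{\lambda,\theta}\varphi=E(\lambda)\varphi$ for almost every $\theta$.
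\item[(iv)] The one-sided derivatives of $E$ satisfy $E'(\lambda_c-)\le3\ep$ and $E'(\lambda_c+)\ge1-\ep$.
\end{itemize}
Moreover, $\lambda_c(A)\lambda_c(A^T)=1$. In particular, $\lambda_c=1$ if $A$ is symmetric.
\end{theorem}

\begin{proof}
\textit{Step 1.}
Let $\cL(A)$ be the set of $\lambda>0$ for which $H_{\lambda,0}\psi=E(\lambda)\psi$ has a solution with $\psi(0)=1$ and $\|\psi-\delta_0\|\le\ep$. Let $\cE(A)=\{\lambda:1/\lambda\in\cL(A^T)\}$. By duality, $\lambda\in\cE(A)$ means that
\[
\hat H_\lambda=\lambda K+F(A^Tx)
\]
has such an eigenfunction $\hat\psi$ at the top $E(\lambda)$ of its spectrum. By the Perron--Frobenius theorem, these eigenvalues are simple and the eigenfunctions are positive. Both sets are closed in $(0,\infty)$, by weak compactness and the continuity of $E$. By \eqref{psi}, $\mu=0$ implies $\lambda\in\cL(A)$, and $\hat\mu=0$ implies $\lambda\in\cE(A)$. So the two sets cover $(0,\infty)$, by Proposition \ref{prop:dich}.

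The function $E$ is convex. By the variational principle, at a point of $\cL(A)$ it has a supporting line of slope
\[
\frac{\langle\psi,V\psi\rangle}{\|\psi\|^2}\ge\frac{1-\ep^2}{1+\ep^2}\ge1-\ep,
\]
while at a point of $\cE(A)$ it has a supporting line of slope $\langle\hat\psi,K\hat\psi\rangle/\|\hat\psi\|^2\le3\ep$. Hence no point of $\cE(A)$ lies strictly to the right of a point of $\cL(A)$. Since $E(\frac12)\ge1$ and $E(1)\le1+2\eta_0$, we have $\frac12\notin\cL(A)$, and by duality $2\notin\cE(A)$. We conclude that
\[
\cE(A)=(0,\lambda_c],\qquad\cL(A)=[\lambda_c,\infty)
\]
for some $\lambda_c$. This proves (iv) and the identity $\lambda_c(A)\lambda_c(A^T)=1$.

\medskip\noindent\textit{Step 2.}
Let $\lambda>\lambda_c$. Then $\lambda\notin\cE(A)$, so $\hat\mu>0$, and Proposition \ref{prop:dich} gives the exponential decay. If $\varphi$ is a normalized eigenfunction of $H_{\lambda,\theta}$ with eigenvalue $E(\lambda)$, then \eqref{tilde} shows that
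\[
\sum_{x:\,\theta+Ax\in W_j}|\varphi(x)|^2\ge\frac1{100}
\]
for all large $j$. By dominated convergence, $\theta+Ax=0$ for some $x$. The converse follows by translation, and (i) is proved.

\medskip\noindent\textit{Step 3.}
Let $\lambda\le\lambda_c$ and $\Psi(\theta)=\sum_n\hat\psi(n)e^{2\pi in\cdot\theta}$. The Fourier transform carries $\hat H_\lambda$ to the operator
\[
(\mathcal Tf)(\theta)=\frac1{2N}\sum_{e\in\cS}f(\theta+Ae)+\lambda F(\theta)f(\theta)
\]
on $L^2(\TT^d)$. Thus $\mathcal T\Psi=E(\lambda)\Psi$, and $h(x)=\Psi(\theta+Ax)$ solves the eigenvalue equation for almost every $\theta$. Since $\langle|\Psi|,\mathcal T|\Psi|\rangle\ge\langle\Psi,\mathcal T\Psi\rangle$, the top eigenvalue is simple and $\int\Psi=1$, we have $\Psi\ge0$.

Suppose that $\hat\psi\in\ell^1$. Then $\Psi$ is continuous and the equation holds for all $\theta$. The zero set of $\Psi$ is invariant under the dense group $A\ZZ^d$, so it is empty, and $h$ is bounded above and away from zero. For $\varphi\in\ell^2$, summation by parts gives
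\[
\langle\varphi,(E(\lambda)-H_{\lambda,\theta})\varphi\rangle=\frac1{4N}\sum_{x}\sum_{e\in\cS}h(x)h(x+e)\Big|\frac{\varphi(x+e)}{h(x+e)}-\frac{\varphi(x)}{h(x)}\Big|^2 .
\]
This vanishes only if $\varphi$ is a multiple of $h$, that is, only if $\varphi=0$. So $E(\lambda)$ is not an eigenvalue for any $\theta$.

If $\lambda<\lambda_c$, then $\hat\psi$ decays exponentially, by (i) applied to $A^T$. Hence $\Psi$ is analytic and (ii) follows. If $\lambda=\lambda_c$, then $E(\lambda)$ is an eigenvalue of $H_{\lambda,0}$, so $\hat\psi\notin\ell^1$. Exchanging $A$ and $A^T$ gives $\psi\notin\ell^1$. This proves (iii) and the theorem.
\end{proof}

\begin{remark}
The transition is visible at every phase $\theta$. Let $j$ be large and let $\varphi$ be a unit vector with $\langle\varphi,(E(\lambda)-H_{\lambda,\theta})\varphi\rangle\le\eta_j/200$. If $\lambda>\lambda_c$, then \eqref{tilde} shows that $\varphi$ has mass at least $1/200$ on a set whose points are more than $\ell_j$ apart. If $\lambda<\lambda_c$, the dual inequality shows that its Fourier transform has mass at least $1/200$ on $W_j$.
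\end{remark}

\begin{remark}
Theorem \ref{thm:main} concerns the edge of the spectrum, and does not determine the spectral type in an interval of energies. The constant $N_0$ given by the proof is very large. The dimensions $2\le d\le4$ remain open, since \eqref{five} fails there for any choice of the exponents. In dimension two, the computations of \cite{SS} suggest a multifractal ground state at the self-dual point. We conjecture that for $2\le d\le4$ and almost every symmetric $A$ the transition still takes place at $\lambda=1$, but is continuous.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AA} S. Aubry and G. Andr\'e, \emph{Analyticity breaking and Anderson localization in incommensurate lattices}, Ann. Israel Phys. Soc. \textbf{3} (1980), 133--164.

\bibitem{AYZ} A. Avila, J. You and Q. Zhou, \emph{Sharp phase transitions for the almost Mathieu operator}, Duke Math. J. \textbf{166} (2017), 2697--2718.

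\bibitem{BFS} V. Bach, J. Fr\"ohlich and I. M. Sigal, \emph{Renormalization group analysis of spectral problems in quantum field theory}, Adv. Math. \textbf{137} (1998), 205--298.

\bibitem{Bo} J. Bourgain, \emph{Anderson localization for quasi-periodic lattice Schr\"odinger operators on $\ZZ^d$, $d$ arbitrary}, Geom. Funct. Anal. \textbf{17} (2007), 682--706.

\bibitem{BGS} J. Bourgain, M. Goldstein and W. Schlag, \emph{Anderson localization for Schr\"odinger operators on $\ZZ^2$ with quasi-periodic potential}, Acta Math. \textbf{188} (2002), 41--86.

\bibitem{CSZ} H. Cao, Y. Shi and Z. Zhang, \emph{Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators}, arXiv:2603.07180.

\bibitem{CT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

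\bibitem{DVH} P. Das, L. Vidmar and M. Hopjan, \emph{Eigenstate transitions and critical transport in 3D Aubry--Andr\'e model}, arXiv:2610.15842.

\bibitem{De} F. Delyon, \emph{Absence of localisation in the almost Mathieu equation}, J. Phys. A \textbf{20} (1987), L21--L23.

\bibitem{DH} T. Devakul and D. A. Huse, \emph{Anderson localization transitions with and without random potentials}, Phys. Rev. B \textbf{96} (2017), 214201.

\bibitem{FSW} J. Fr\"ohlich, T. Spencer and P. Wittwer, \emph{Localization for a class of one dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. \textbf{132} (1990), 5--25.

\bibitem{GJLS} A. Y. Gordon, S. Jitomirskaya, Y. Last and B. Simon, \emph{Duality and singular continuous spectrum in the almost Mathieu equation}, Acta Math. \textbf{178} (1997), 169--183.

\bibitem{HS} T. Hara and G. Slade, \emph{Mean-field critical behaviour for percolation in high dimensions}, Comm. Math. Phys. \textbf{128} (1990), 333--391.

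\bibitem{J99} S. Jitomirskaya, \emph{Metal-insulator transition for the almost Mathieu operator}, Ann. of Math. \textbf{150} (1999), 1159--1175.

\bibitem{J21} S. Jitomirskaya, \emph{On point spectrum of critical almost Mathieu operators}, Adv. Math. \textbf{392} (2021), 107997.

\bibitem{JLS} S. Jitomirskaya, W. Liu and Y. Shi, \emph{Anderson localization for multi-frequency quasi-periodic operators on $\ZZ^d$}, Geom. Funct. Anal. \textbf{30} (2020), 457--481.

\bibitem{KPS} Yu. Karpeshina, L. Parnovski and R. Shterenberg, \emph{Bethe--Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schr\"odinger operators}, arXiv:2010.05881.

\bibitem{Ko} S. M. Kozlov, \emph{Ground states of quasiperiodic operators}, Dokl. Akad. Nauk SSSR \textbf{271} (1983), 532--536.

\bibitem{Kr} H. Kr\"uger, \emph{Absolutely continuous spectrum for quasi-periodic Schr\"odinger operators}, arXiv:1306.4395.

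\bibitem{MW} C. Manai and S. Warzel, \emph{Phase diagram of the quantum random energy model}, J. Stat. Phys. \textbf{180} (2020), 654--664.

\bibitem{SS} A. Szab\'o and U. Schneider, \emph{Mixed spectra and partially extended states in a two-dimensional quasiperiodic model}, Phys. Rev. B \textbf{101} (2020), 014205.

\end{thebibliography}
\end{document}
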